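\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmBBV}{Theorem BBV}
\newtheorem*{problem}{Sprind\v zuk's Problem for Hausdorff Measure}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vf}{\mathbf f}
\newcommand{\vu}{\mathbf u}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}
\newcommand{\vs}{\boldsymbol\sigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
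\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Sprind\v zuk's problem for Hausdorff measure]{Sprind\v zuk's problem on small values at several points: the Hausdorff theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sprind\v zuk conjectured, and Bernik proved in 1980, that if $w>n+1-m$ then for almost all $\vx\in\R^m$ only finitely many integer polynomials $P$ of degree at most $n$ satisfy $|P(x_1)\cdots P(x_m)|<H(P)^{-w}$. We show that the exceptional set has Hausdorff dimension $m-1+(n+1)/(w+m)$, for all $n\ge m\ge2$ and all such $w$. This follows from a zero--infinity law for Hausdorff measure, which we prove for products of inhomogeneous linear forms with coefficients on arbitrary nondegenerate analytic manifolds. When each form is bounded separately, as in the work of Beresnevich, Bernik and Budarina, we prove the convergence case for Hausdorff measures of codimension less than $1/2$.
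\end{abstract}

\maketitle

\section{Introduction: systems of small linear forms}

Fix integers $n\ge m\ge2$ and put $N=n+1$. For $1\le j\le m$ let $U_j\subset\R^{d_j}$ be an open ball, and let
\[
\vf_j:U_j\to\R^{N},\qquad g_j:U_j\to\R
\]
be real analytic. We assume throughout that each $\vf_j$ is \emph{nondegenerate}, meaning that its $N$ coordinate functions are linearly independent over $\R$. Put $U=U_1\times\dots\times U_m$ and $d=d_1+\dots+d_m$. A vector $\va\in\Z^N$ determines the $m$ functions
\[
F_j(\vx_j)=\va\cdot\vf_j(\vx_j)+g_j(\vx_j).
\]
By an \emph{approximating function} we mean a non-increasing function $\psi:(0,\infty)\to(0,\infty)$. Our main object is the set
\[
W^\times(\psi)=\Big\{\vx\in U:\ \prod_{j=1}^m|F_j(\vx_j)|<\psi(|\va|)\ \text{ for infinitely many }\va\in\Z^N\Big\}.
\]
We also consider, for approximating functions $\psi_1,\dots,\psi_m$, the set
\[
W(\psi_1,\dots,\psi_m)=\left\{\vx\in U:\begin{array}{l}|F_j(\vx_j)|<\psi_j(|\va|)\quad(1\le j\le m)\\ \text{for infinitely many }\va\in\Z^N\end{array}\right\}.
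\]

The classical case is $\vf_j(x)=(1,x,\dots,x^n)$ and $g_j=0$. Then $F_1,\dots,F_m$ are one and the same integer polynomial $P$, evaluated at $m$ independent points, and $|\va|$ is its height $H(P)$. Write $L_{n,m}(w)$ for the set of $\vx\in\R^m$ such that
\begin{equation}\label{poly}
|P(x_1)\cdots P(x_m)|<H(P)^{-w}
\end{equation}
for infinitely many $P\in\Z[x]$ of degree at most $n$. By the pigeonhole principle, $L_{n,m}(w)=\R^m$ when $w<n+1-m$. Sprind\v zuk conjectured that this exponent is almost surely optimal, and Bernik \cite{Bernik80} confirmed it.

\begin{thmB}
If $w>n+1-m$, then $L_{n,m}(w)$ has Lebesgue measure zero.
\end{thmB}

For a single point the corresponding statement is Mahler's conjecture, and the dimension of the exceptional set has been known since 1983. For several points one is led to the following question.

\begin{problem}
Find the Hausdorff dimension of $L_{n,m}(w)$ for every $w>n+1-m$. More generally, find the Hausdorff $s$-measure $\HH^s(W^\times(\psi))$ for all nondegenerate $\vf_1,\dots,\vf_m$.
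\end{problem}

This does not reduce to a question about one form. For the individual factors, \eqref{poly} only forces $|P(x_j)|<H(P)^{-w/m}$ for some $j$. When $w<mn$, that inequality has infinitely many solutions at every real number. One therefore has to control the values of a single $P$ at all the points together. The main obstacle is that $P$ may have clusters of roots, of different sizes and multiplicities, near the different points.

\smallskip
\noindent{\bf Notation.} For a vector, $|\cdot|$ is the supremum norm. For a multi-index $\alpha$, it is the order. Lebesgue measure is denoted by $\vol$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Constants may depend on the maps $\vf_j,g_j$, the cube on which we work, the exponents and the approximating functions. They are independent of the subdivision parameter $R$ of Section~\ref{proofs} unless it appears as a subscript.

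\subsection{Earlier work on the problem}

For Lebesgue measure the main steps were as follows.
\begin{itemize}
\item[1965.] Sprind\v zuk proved Mahler's conjecture, see \cite{Sprindzuk}.
\item[1980.] Bernik \cite{Bernik80} proved Theorem B.
\item[1998.] Kleinbock and Margulis \cite{KM} extended the result for one form to all nondegenerate manifolds. Their method was later carried over to systems of forms in \cite{KMW} and \cite{ABRS}.
\item[2017.] Beresnevich, Bernik and Budarina \cite{BBB}, whose framework we use, proved a Khintchine type theorem for $W(\psi,\dots,\psi)$ with $g_j=0$.
\end{itemize}
For Hausdorff measure, most of what is known concerns a single form or gives lower bounds.
\begin{itemize}
\item[1970.] Baker and Schmidt \cite{BS} showed that the real numbers $x$ with $|P(x)|<H(P)^{-w}$ infinitely often form a set of dimension at least $(n+1)/(w+1)$, for $w>n$.
\item[1983.] Bernik \cite{Bernik83} proved the matching upper bound.
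\item[2006.] Beresnevich, Dickinson and Velani \cite{BDV} proved the divergence case for one form on a nondegenerate manifold. Badziahin, Beresnevich and Velani \cite{BBV} later added an inhomogeneous term.
\item[2017.] The divergence case for $W(\psi,\dots,\psi)$ was proved for Hausdorff measures in \cite{BBB}. The convergence case there is for Lebesgue measure.
\end{itemize}
We are not aware of an earlier sharp upper bound for the dimension of $L_{n,m}(w)$ valid for general $n$, $m$ and $w$.

\subsection{Main results and their corollaries}

The first theorem solves the problem stated above.

\begin{theorem}\label{thm1}
Let $\psi$ be an approximating function and let $d-1<s<d$. Then
\[
\HH^s(W^\times(\psi))=\begin{cases}
0&\text{if }\ \displaystyle\sum_{h=1}^\infty h^n\Big(\frac{\psi(h)}{h^m}\Big)^{s-d+1}<\infty,\\[3ex]
\infty&\text{if }\ \displaystyle\sum_{h=1}^\infty h^n\Big(\frac{\psi(h)}{h^m}\Big)^{s-d+1}=\infty.
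\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor1}
For every $w>n+1-m$,
\[
\dim_\HH L_{n,m}(w)=m-1+\frac{n+1}{w+m},
\]
and $L_{n,m}(w)$ has infinite Hausdorff measure in this dimension. The same holds for the set $L_{n,m}(w)\setminus\bigcup_{w'>w}L_{n,m}(w')$ of points with exponent exactly $w$. Both statements remain true if $P$ runs instead over monic integer polynomials of degree $n+1$.
\end{corollary}

For separate inequalities we obtain a convergence theorem in a range of $s$ whose length does not depend on $n$, $m$ or the manifolds.

\begin{theorem}\label{thm2}
Let $\psi_1,\dots,\psi_m$ be approximating functions, put $\psi_*=\min_j\psi_j$, and let $d-\frac12<s<d$. Then $\HH^s(W(\psi_1,\dots,\psi_m))=0$ provided that
\[
\sum_{h=1}^\infty h^{n-m}\,\psi_1(h)\cdots\psi_m(h)\Big(\frac{\psi_*(h)}h\Big)^{s-d}<\infty .
\]
\end{theorem}

\begin{corollary}\label{cor2}
Suppose that $d_j=1$ and $g_j=0$ for all $j$, and let $\psi(h)=h^{-v}$. Then
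\[
\dim_\HH W(\psi,\dots,\psi)=\frac{n+1}{v+1}\qquad\text{whenever}\qquad \frac{n+1}m\le v+1\le\frac{n+1}{m-\frac12}.
\]
\end{corollary}

\begin{remark}
Theorem \ref{thm1} covers every exponent of approximation. Theorem \ref{thm2} is only a partial answer for $W(\psi_1,\dots,\psi_m)$, and we claim nothing about that set for $s\le d-\frac12$. The convergence proofs also apply to a single form, but our subject is $m\ge2$.
\end{remark}

Both theorems come from one inequality, Proposition \ref{key}. To prove it we reveal the base $R$ digits of $\vx_1,\dots,\vx_m$ in turn, and keep track of a convex body of coefficient vectors that could still give a solution. Suppose that a solution appears, at the current scale, to vanish to order $k$ at $\vx_j$. Then the next digit divides the volume of the body by about $R^{2k-1}$, unless that digit lies near one of boundedly many hypersurfaces determined by the earlier digits. The body always contains a non-zero integer point, so its volume cannot drop too far. A very good solution thus forces many digits of $\vx$ into special position, and this gives an economical cover.

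\section{Proofs of the main theorems}\label{proofs}

\subsection{Preliminaries}

The \emph{$s$-cost} of a countable family of sets $B_i\subset\R^d$ is $\sum_i(\diam B_i)^s$. We use the following standard fact, see \cite[Lemma 3.10]{BD}.

\begin{lemma}[Hausdorff--Cantelli]\label{HC}
If a family has finite $s$-cost, then the points lying in infinitely many of its members form an $\HH^s$-null set.
\end{lemma}

Let $K\subset\R^{N+1}$ be compact, convex and symmetric about $0$, and let $V=\spn K$. Call $K$ \emph{full} if its integer points span $V$. For a full $K\ne\{0\}$, let $v(K)$ be the volume of $K$ in $V$ divided by the covolume of the lattice $V\cap\Z^{N+1}$.

\begin{lemma}\label{count}
If $K\neq\{0\}$ is full, then $v(K)\asymp\#(K\cap\Z^{N+1})$, with constants depending only on $N$.
\end{lemma}

\begin{proof}
This is classical. Let $\nu=\dim V$. Some translate of $\frac12K$ in $V$ contains at least $2^{-\nu}v(K)$ lattice points, and their differences lie in $K$. Conversely, the parallelepiped spanned by $\nu$ independent integer points of $K$ lies in $\nu K$ and contains a fundamental domain of the lattice. The translates of this domain by the integer points of $K$ are disjoint and lie in $(\nu+1)K$.
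\end{proof}

Next we localise. No $\vf_j(U_j)$ lies in a proper subspace of $\R^N$, so we can choose $\vx_1,\dots,\vx_m$ one after another with $\vf_1(\vx_1),\dots,\vf_m(\vx_m)$ linearly independent. The set $Z\subset U$ on which these vectors are dependent is therefore a proper analytic subset. It has dimension at most $d-1$ and may be ignored. Cover $U\setminus Z$ by countably many small cubes. After a translation and a dilation, it suffices to prove the convergence statements on
\[
X=[0,1)^d,\qquad\text{assuming that}\qquad X^*=[-1,2]^d\subset U\setminus Z.
\]
Write $X_j$ and $X_j^*$ for the factors of these cubes in $\R^{d_j}$. At each point of $X_j^*$ the partial derivatives of $\vf_j$ of all orders span $\R^N$. By compactness there is $l\ge1$ with
\begin{equation}\label{nondeg}
\max_{|\alpha|\le l}|\va\cdot\partial^\alpha\vf_j(\vy)|\asymp|\va|\qquad(\va\in\R^N,\ \vy\in X_j^*,\ 1\le j\le m).
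\end{equation}

For $\vx\in X$ and $\va\in\Z^N\setminus\{0\}$ put
\[
\gamma_{j,i}=\frac1{|\va|}\max_{|\alpha|=i}|\partial^\alpha F_j(\vx_j)|\quad(0\le i\le l),\qquad \eps_j=\gamma_{j,0}.
\]
By \eqref{nondeg}, $\max_i\gamma_{j,i}\asymp1$ once $|\va|$ is large. If $\eps_j>0$, let
\[
r_j=\max\{r\in(0,1]:\gamma_{j,i}\,r^i\le\eps_j\text{ for }1\le i\le l\},\qquad\delta_j=\eps_j/r_j.
\]
Roughly, $r_j$ is the distance from $\vx_j$ to a complex zero of $F_j$, and $\delta_j$ is small when that zero is nearly multiple. Explicitly,
\begin{equation}\label{delta}
\delta_j=\max\Big(\eps_j,\ \max_{1\le i\le l}\eps_j^{1-1/i}\gamma_{j,i}^{1/i}\Big)\lesssim\gamma_{j,1}+\eps_j^{1/2}\lesssim1.
\end{equation}

\begin{proposition}\label{key}
Let $0<c<1$ and $\eta>0$. For $\HH^{d-c}$-almost every $\vx\in X$, all but finitely many $\va\in\Z^N$ satisfy $\eps_1\cdots\eps_m>0$ and
\begin{equation}\label{keyineq}
|\va|^{N+\eta}\,\big(\min_jr_j\big)^{-c}\prod_{j=1}^m r_j\,\delta_j^{\,2-2c}\ge1 .
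\end{equation}
\end{proposition}

The proof occupies the next two subsections.

\subsection{One subdivision}

For an integer $R\ge3$ let $\mathcal G_R=\{0,\frac1R,\dots,\frac{R-1}R\}^D$.

\begin{lemma}\label{step}
Given $D$, $l$, $N$ and $L\ge1$, there is a constant $C$, independent of $R$, with the following property. Let $K$ be a symmetric convex body in a real vector space $V$ with $1\le\dim V\le N+1$. Let $\vb\mapsto P_\vb$ be a linear map from $V$ to the real polynomials of degree at most $l$ in $D$ variables. For $\vy\in\mathcal G_R$ and $1\le k\le l$ put
\[
K(\vy,k)=\{\vb\in K:|\partial^\alpha P_\vb(\vy)|\le LR^{|\alpha|-k}\text{ for all }|\alpha|\le k\}.
\]
Then there is a function $\theta:\mathcal G_R\to[0,1]$ such that:
\begin{itemize}
\item[(i)] $\sum_{\vy\in\mathcal G_R}R^{\theta(\vy)}\le CR^D\log R$;
\item[(ii)] if some $\vb\in K(\vy,k)$ satisfies $\max_{|\alpha|=k}|\partial^\alpha P_\vb(\vy)|\ge1/L$, then
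\[
\vol K(\vy,k)\le C\,R^{-(2k-1)(1-\theta(\vy))}\vol K .
\]
\end{itemize}
\end{lemma}

\begin{proof}
In this proof constants depend only on $D,l,N,L$. By John's ellipsoid theorem we may identify $V$ with $\R^\nu$ so that $K$ lies between the Euclidean balls of radii $\nu^{-1/2}$ and $1$ about the origin. Write $P_\vb=\vb\cdot G$, where $G=(G_1,\dots,G_\nu)$ is a vector of polynomials. Let $J$ be the vector of all the polynomials
\[
G_u\,\partial_iG_{u'}-G_{u'}\,\partial_iG_u\qquad(1\le u,u'\le\nu,\ 1\le i\le D).
\]
Let $\rho(\vy)$ be the largest $\rho\in[0,1]$ such that
\begin{equation}\label{reg}
\rho^{|\alpha|}|\partial^\alpha G(\vy)|\le|G(\vy)|\quad\text{and}\quad\rho^{|\alpha|}|\partial^\alpha J(\vy)|\le|J(\vy)|\qquad\text{for all }\alpha\ne0.
\end{equation}
Define $\theta$ by $R^{\theta(\vy)}=\min(R,1/\rho(\vy))$.

(i) Let $1/R\le\delta\le1$ and suppose that $\rho(\vy)<\delta$. Then some component $S_0$ of $G$ or $J$ satisfies $\delta^{|\alpha|}|\partial^\alpha S_0(\vy)|>|S_0(\vy)|$ for some $\alpha$. Passing from $S_0$ to $\partial^\alpha S_0$ one derivative at a time, we find a polynomial $S=\partial^\beta S_0$ and an index $i$ with
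\begin{equation}\label{logder}
\delta\,|\partial_iS(\vy)|>|S(\vy)|.
\end{equation}
There are $O(1)$ possible pairs $(S,i)$. Fix one of them, and fix a line parallel to the $i$th axis. If $S$ vanishes identically on the line, then \eqref{logder} has no solution there. Otherwise $\partial_iS/S=\sum_\zeta(y_i-\zeta)^{-1}$ on the line, the sum being over at most $2l$ complex roots. So \eqref{logder} places $y_i$ within $2l\delta$ of a root. This leaves $O(\delta R)$ grid points on each line, and hence
\[
\#\{\vy\in\mathcal G_R:\rho(\vy)<\delta\}\lesssim\delta R^D.
\]
Letting $\delta$ run over the powers of two in $[1/R,1]$, we get
\[
\sum_\vy R^{\theta(\vy)}\le R^D+\sum_\delta\frac2\delta\,\#\{\vy:\rho(\vy)<\delta\}\lesssim R^D\log R.
\]

(ii) Write $\rho=\rho(\vy)$, and let $C'\ge1$ be a large constant. If $R\rho\le C'$, then $R^{1-\theta(\vy)}\le C'$ and the bound is trivial. So assume that $R\rho>C'$. Then $R^{1-\theta(\vy)}=R\rho$.

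Take $\vb\in K(\vy,k)$ and $|\alpha|=k$ with $|\partial^\alpha P_\vb(\vy)|\ge1/L$, and write $\partial^\alpha=\partial^\beta\partial_i$. Choose $u$ with $|G_u(\vy)|=|G(\vy)|=:M$. By \eqref{reg},
\[
M\ge\rho^k|\partial^\alpha G(\vy)|\gtrsim\rho^k.
\]
The polynomial $S=G_u\,\partial_iP_\vb-P_\vb\,\partial_iG_u$ is a linear combination of components of $J$ with coefficients bounded by $1$. By the Leibniz rule, $\partial^\beta S-G_u\,\partial^\alpha P_\vb$ is a sum of $O(1)$ terms $\pm\,\partial^{\alpha-\alpha'}G_u\,\partial^{\alpha'}P_\vb$ with $|\alpha'|<k$. By \eqref{reg} and the definition of $K(\vy,k)$, each of these terms is at most
\[
M\rho^{|\alpha'|-k}\cdot LR^{|\alpha'|-k}\le ML/C'
\]
in absolute value at $\vy$. If $C'$ is large enough, it follows that $|\partial^\beta S(\vy)|\ge M/(2L)$. Using \eqref{reg} again,
\[
|J(\vy)|\ge\rho^{k-1}|\partial^\beta J(\vy)|\gtrsim\rho^{k-1}M\gtrsim\rho^{2k-1}.
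\]
Thus for some $i'$ the vectors $G(\vy)$ and $\partial_{i'}G(\vy)$ span a parallelogram of area $\gtrsim\rho^{2k-1}$. Every $\vb'\in K(\vy,k)$ lies in the unit ball and satisfies
\[
|\vb'\cdot G(\vy)|\le LR^{-k},\qquad|\vb'\cdot\partial_{i'}G(\vy)|\le LR^{1-k}.
\]
Therefore $\vol K(\vy,k)\lesssim(R\rho)^{-(2k-1)}$. Since $\vol K\gtrsim1$, this proves (ii).
\end{proof}

\begin{remark}
Summing over dyadic distances to a degenerate locus, as in (i), is a familiar device. It is used around the critical point of a single form in \cite[\S2]{HSS}. Here the locus is attached to the whole body $K$, so it is known before a solution is chosen. Below we also pass repeatedly to the span of the integer points that survive a subdivision. This is related to the determinant method of \cite{BP} and to the induction over sublattices in \cite{KM}.
\end{remark}

\subsection{Proof of Proposition \ref{key}}

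We may assume that $\eta\le1$. Put
\[
A=\frac{N+2}{1-c},\qquad\xi=\frac\eta{8ml}.
\]
Let $R$ be a large integer, to be fixed in Step 3. Let $Q$ run over the powers of two that are large in terms of $R$, and put
\[
q=\log_RQ,\qquad T=\lceil Aq\rceil+1\le(A+1)q.
\]

\medskip
\noindent{\bf Step 1: Profiles.} Let $\vx\in X$ and $Q/2<|\va|\le Q$. Let $\Gamma_{j,i}$ be the least integer power of two that is at least $\max(\gamma_{j,i},Q^{-A})$. For some constant $C_0$ we then have
\begin{equation}\label{profile}
Q^{-A}\le\Gamma_{j,i}\le C_0,\qquad\max_i\Gamma_{j,i}\ge1/C_0 .
\end{equation}
A \emph{profile} is any array $\Gamma=(\Gamma_{j,i})$ of integer powers of two satisfying \eqref{profile}. There are $(\log Q)^{O(1)}$ profiles. Given a profile, put
\begin{equation}\label{phi}
\phi_j(t)=\max_{0\le i\le l}\Gamma_{j,i}R^{-it}\ \ge\ C_0^{-1}R^{-lt}\qquad(t\ge0).
\end{equation}
The function $-\log_R\phi_j$ is concave and piecewise linear, with slopes in $\{0,\dots,l\}$. For $1\le k\le l$ let $\tau_{j,k}\ge0$ be the length of the initial interval on which its slope is at least $k$. Since $\phi_j(t)=\Gamma_{j,0}$ for large $t$,
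\begin{equation}\label{tau}
\sum_{k=1}^l\tau_{j,k}=\log_R\frac{\phi_j(0)}{\Gamma_{j,0}}.
\end{equation}
We take $R\ge C_0$, so that every $\tau_{j,k}$ is at most $T$.

\medskip
\noindent{\bf Step 2: The convex bodies.} A \emph{cube of level $t$} is a half-open cube of the grid $R^{-t}\Z^{d_j}$ in $X_j$, or of the grid $R^{-t}\Z^d$ in $X$. For $\vx\in X$, let $\vz_{j,t}$ be the lower corner of the cube of level $t$ that contains $\vx_j$. For $\vb=(\vb',b'')\in\R^N\times\R$ put
\[
F_j^\vb=\vb'\cdot\vf_j+b''g_j,\qquad\|\vb\|_{j,t}=\max_{|\alpha|\le l}R^{-t|\alpha|}\,|\partial^\alpha F_j^\vb(\vz_{j,t})|.
\]
Suppose that $(\vx,\va)$ has profile $\Gamma$, and write $\hat\va=(\va,1)$. Taylor's formula at $\vx_j$ gives $\|\hat\va\|_{j,t}\lesssim Q\phi_j(t)+QR^{-(l+1)t}$. By \eqref{phi},
\begin{equation}\label{target}
\|\hat\va\|_{j,t}\le C_1Q\phi_j(t)
\end{equation}
with a constant $C_1$ independent of $R$.

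Now fix $Q$ and a profile $\Gamma$, and let $\vx\in X$ be arbitrary. The construction that follows does not involve any particular $\va$. Start with the full body $K=[-Q,Q]^N\times[-1,1]$. Run through the \emph{stages} $(t,j)$, where $1\le t\le T$ and $1\le j\le m$, in lexicographic order. At stage $(t,j)$ replace the current body $K$ by $K'$, where
\[
K^\circ=\{\vb\in K:\|\vb\|_{j,t}\le C_1Q\phi_j(t)\},\qquad K'=K^\circ\cap\spn(K^\circ\cap\Z^{N+1}).
\]
All the bodies so obtained are full.

We attach a number $\theta_{j,t}(\vx)\in[0,1]$ to each stage. If $t\le l$ or $K=\{0\}$, it is $0$. Otherwise, for $\vb\in\spn K$, let $P_\vb$ be the Taylor polynomial of degree $l$ at the origin of the function
\[
\Phi_\vb(\vy)=\frac{F_j^\vb(\vz_{j,t-1}+R^{1-t}\vy)}{C_1Q\phi_j(t-1)}.
\]
By \eqref{phi}, for $\vb\in K$, $\vy\in[0,1]^{d_j}$ and $|\alpha|\le l$,
\begin{equation}\label{taylor}
|\partial^\alpha(\Phi_\vb-P_\vb)(\vy)|\lesssim\frac{R^{(1-t)(l+1)}}{\phi_j(t-1)}\lesssim R^{1-t}\le R^{-l}.
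\end{equation}
Fix $L\ge8C_1$, independent of $R$, such that the left side of \eqref{taylor} is at most $(L-1)R^{-l}$. Apply Lemma \ref{step} to $K$ and $\vb\mapsto P_\vb$, with $D=d_j$ and this $L$, and put
\[
\theta_{j,t}(\vx)=\theta(\vy_0),\qquad\text{where}\quad\vy_0=R^{t-1}(\vz_{j,t}-\vz_{j,t-1})\in\mathcal G_R.
\]
The function $\theta$ used here depends only on the corners met at earlier stages.

\medskip
\noindent{\bf Step 3: The exceptional set.} Let $C_2\ge1$ be at least the constant of Lemma \ref{step} for each $D=d_j$. By Lemma \ref{count} we may also assume that $v(K_1)\le C_2v(K_2)$ whenever $\{0\}\ne K_1\subset K_2$ are full. Since $C_2$ is independent of $R$, we can fix $R$ so large that $(C_2\log R)^{m(A+1)}\le R^\xi$. Then
\begin{equation}\label{loss}
(C_2\log R)^{mT}\le Q^\xi .
\end{equation}
For real $0\le\tau\le T$ put
\[
\Theta_j(\tau)=\sum_{1\le t\le\tau}\theta_{j,t}(\vx),\qquad\Theta(\tau)=\sum_{j=1}^m\Theta_j(\tau).
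\]
For an integer $t\le T$, the number $\Theta(t)$ depends only on the cube of level $t$ that contains $\vx$. Sum over the corners one stage at a time, starting from the last. Lemma \ref{step}(i) and \eqref{loss} give
\[
\sum_{\text{cubes of level }t\text{ in }X}R^{\Theta(t)}\le(C_2\log R)^{mt}R^{dt}\le Q^\xi R^{dt}.
\]
Call a cube of level $t$ \emph{heavy} if $\Theta(t)>ct+2\xi q$ on it. There are at most $Q^{-\xi}R^{(d-c)t}$ such cubes. Hence the heavy cubes of all levels $t\le T$, for all profiles, have total $(d-c)$-cost at most $Q^{-\xi}(\log Q)^{O(1)}$. This is summable over powers of two. By Lemma \ref{HC}, for $\HH^{d-c}$-almost every $\vx\in X$, all large $Q$ and all profiles, we have
\begin{equation}\label{light}
\Theta(\tau)\le c\tau+2\xi q\qquad(0\le\tau\le T).
\end{equation}

\medskip
\noindent{\bf Step 4: The volume inequality.} Fix such an $\vx$ and $Q$. Let $Q/2<|\va|\le Q$, and run the construction with the profile of $(\vx,\va)$. By \eqref{target}, the non-zero integer point $\hat\va$ belongs to every body.

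Say that a stage $(t,j)$ has \emph{order} $k\ge1$ if $t>l$ and $-\log_R\phi_j$ has slope $k$ throughout $[t-1,t]$. We claim that at such a stage
\begin{equation}\label{shrink}
\vol K^\circ\le C_2R^{-(2k-1)(1-\theta_{j,t})}\vol K,
\end{equation}
where the volumes are taken in $\spn K$.

On $[t-1,t]$ we have $\phi_j(t')=\Gamma_{j,k}R^{-kt'}$. So every $\vb\in K^\circ$ satisfies $|\partial^\alpha\Phi_\vb(\vy_0)|\le R^{|\alpha|-k}$ for $|\alpha|\le l$. By \eqref{taylor} and the choice of $L$, it follows that $K^\circ\subset K(\vy_0,k)$.

Moreover $\Gamma_{j,k}R^{-kt}\ge\Gamma_{j,0}\ge Q^{-A}$. Hence $\Gamma_{j,k}\ge2Q^{-A}$, which forces $\gamma_{j,k}>\Gamma_{j,k}/2$. At the point $\vy_1=R^{t-1}(\vx_j-\vz_{j,t-1})$ we therefore have
\[
\max_{|\alpha|=k}|\partial^\alpha\Phi_{\hat\va}(\vy_1)|=\frac{|\va|\,\gamma_{j,k}}{C_1Q\,\Gamma_{j,k}}\ge\frac1{4C_1}.
\]
The coefficients of $P_{\hat\va}$ are bounded by $1$ because of \eqref{target}, and $|\vy_1-\vy_0|\le1/R$. Together with \eqref{taylor}, this gives
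\[
\max_{|\alpha|=k}|\partial^\alpha P_{\hat\va}(\vy_0)|\ge\frac1{4C_1}-O\Big(\frac1R\Big)\ge\frac1L,
\]
as $R$ is large. Lemma \ref{step}(ii) now yields \eqref{shrink}.

We follow $v(K)$ through the construction. It starts at $2^{N+1}Q^N$, and by Lemma \ref{count} it ends at a value $\gtrsim1$. The dimension of $\spn K$ drops at no more than $N$ stages, and at those $v(K')\le C_2v(K)$. At every other stage $K'=K^\circ$, so $v(K')\le v(K)$, and \eqref{shrink} applies if the stage has an order. Taking logarithms and using \eqref{loss}, we find
\begin{equation}\label{budget}
\sum_{k=1}^l\ \sum_{(t,j)\text{ of order }k}(2k-1)(1-\theta_{j,t})\le(N+\xi)q+O(1).
\end{equation}
The term $O(1)$ absorbs the stages at which the dimension drops.

Put $\omega_1=1$ and $\omega_k=2$ for $k\ge2$, so that $2k-1=\omega_1+\dots+\omega_k$. A stage $(t,j)$ of order $k$ satisfies $t\le\tau_{j,k'}$ exactly when $k'\le k$. Among the stages with $t\le\tau_{j,1}$, only $O(1)$ have no order: those with $t\le l$, and those for which $-\log_R\phi_j$ has a corner in $(t-1,t)$. So \eqref{budget} becomes
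\begin{equation}\label{budget2}
\sum_{j=1}^m\sum_{k=1}^l\omega_k\big(\tau_{j,k}-\Theta_j(\tau_{j,k})\big)\le(N+\xi)q+O(1).
\end{equation}

\medskip
\noindent{\bf Conclusion.} Let $\tau^*=\max_j\tau_{j,1}$. All the $\theta_{j,t}$ are non-negative, so \eqref{light} gives
\[
\sum_j\Theta_j(\tau_{j,1})\le\Theta(\tau^*)\le c\tau^*+2\xi q,\qquad\Theta_j(\tau_{j,k})\le c\tau_{j,k}+2\xi q.
\]
Use the first bound for the terms of \eqref{budget2} with $k=1$, and the second for the rest. Since $3\xi+4m(l-1)\xi\le\eta/2$, we obtain
\begin{equation}\label{final}
\sum_j\tau_{j,1}-c\tau^*+(2-2c)\sum_j\sum_{k\ge2}\tau_{j,k}\le\Big(N+\frac\eta2\Big)q+O(1).
\end{equation}

For each $j$, the left side of \eqref{final} is at least $(1-c)\sum_k\tau_{j,k}$. By \eqref{tau}, this implies $\Gamma_{j,0}\gtrsim_RQ^{-(N+1)/(1-c)}$. So $\Gamma_{j,0}\ge2Q^{-A}$ for large $Q$, and hence $\eps_j>Q^{-A}$. In particular $\eps_j>0$, and replacing each $\gamma_{j,i}$ by $\max(\gamma_{j,i},Q^{-A})$ changes neither $\eps_j$ nor $r_j$.

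Now $R^{-\tau_{j,1}}$ is the largest $r\le1$ with $\Gamma_{j,i}r^i\le\Gamma_{j,0}$ for all $i$. Together with \eqref{tau}, this shows that
\[
R^{-\tau_{j,1}}\asymp r_j,\qquad R^{-\sum_{k\ge2}\tau_{j,k}}\asymp\eps_j/r_j=\delta_j .
\]
Thus \eqref{final} says that
\[
Q^{N+\eta/2}\big(\min_jr_j\big)^{-c}\prod_jr_j\delta_j^{2-2c}\gtrsim_R1,
\]
and \eqref{keyineq} follows for large $Q$. \qed

\subsection{Solutions with large derivatives}

Proposition \ref{key} will exclude solutions with a nearly multiple zero. The remaining solutions can be counted without loss. The separation into small and large derivatives is standard in the Lebesgue theory, see for instance \cite{BKM,BBV}.

Fix $0<c<1$. For a vector $\vs=(\sigma_1,\dots,\sigma_m)$ of positive numbers put $\sigma_*=\min_j\sigma_j$ and
\[
\Omega(\vs)=\sigma_1\cdots\sigma_m\,\sigma_*^{-c}=\max_i\ \sigma_i^{1-c}\prod_{j\ne i}\sigma_j.
\]
The second expression shows that $\Omega$ increases in each variable. Let $E(Q,\vs)$ be the set of $\vx\in X$ for which some $\va\in\Z^N$ with $|\va|\le Q$ satisfies
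\begin{equation}\label{large}
|F_j(\vx_j)|\le Q\sigma_j,\qquad\max_{|\alpha|\le1}|\partial^\alpha F_j(\vx_j)|\ge Q^{3/4}\qquad(1\le j\le m).
\end{equation}

\begin{lemma}\label{transversal}
If $Q$ is large and $\sigma_*\le Q^{-1/2}$, then $E(Q,\vs)$ has a cover of $(d-c)$-cost $\lesssim Q^N\Omega(\vs)$.
\end{lemma}

\begin{proof}
We use the cubes of the grid $\sigma_*\Z^d$ that meet $E(Q,\vs)$. It suffices to show that their union has volume $\lesssim Q^N\sigma_1\cdots\sigma_m$.

On such a cube, $F_j$ and its first derivatives vary by $O(Q\sigma_*)$. Hence, for a suitable constant $C_3$, the cube lies in $S_1(\va)\times\dots\times S_m(\va)$ for some $|\va|\le Q$, where
\[
S_j(\va)=\Big\{\vy\in[-\tfrac12,\tfrac32]^{d_j}:|F_j(\vy)|\le C_3Q\sigma_j,\ \max_{|\alpha|\le1}|\partial^\alpha F_j(\vy)|\ge\tfrac12Q^{3/4}\Big\}.
\]
For $\vb\in\R^N$ and a large constant $C_4$ let
\[
S_j^*(\vb)=\{\vy\in X_j^*:|\vb\cdot\vf_j(\vy)+g_j(\vy)|\le C_4Q\sigma_j\}.
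\]
We claim that
\begin{equation}\label{shift}
\vol S_j(\va)\lesssim\vol S_j^*(\va+\vu)\qquad\text{for all }\vu\in[0,1]^N.
\end{equation}
Put $\tilde F_j=F_j+\vu\cdot\vf_j$. If $Q\sigma_j\ge1$, then $S_j(\va)\subset S_j^*(\va+\vu)$, because $\tilde F_j-F_j$ is bounded.

Suppose that $Q\sigma_j<1$. Then $S_j(\va)$ is the union, over $i$, of its subsets $S$ on which $|\partial_iF_j|\ge\frac12Q^{3/4}$. Fix $i$, and cut each line parallel to the $i$th axis into intervals of length $Q^{-1/2}$. Let $I$ be one of these intervals containing a point $\vy$ of $S$, and put $M=|\partial_iF_j(\vy)|$. On the concentric interval $3I\subset X_j^*$, both $\partial_iF_j$ and $\partial_i\tilde F_j$ equal $\partial_iF_j(\vy)+O(Q^{1/2})$. They therefore have constant sign and size $\asymp M$. Thus $S\cap I$ has length $\lesssim Q\sigma_j/M$. Also $\tilde F_j(\vy)=O(1)$, so $\tilde F_j$ has a zero on the line within $O(Q^{-3/4})$ of $\vy$. Hence $S_j^*(\va+\vu)\cap3I$ has length $\gtrsim Q\sigma_j/M$. The intervals $3I$ have bounded overlap, and \eqref{shift} follows by Fubini's theorem.

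Multiply \eqref{shift} over $j$, integrate over $\vu$ and sum over $\va$. This gives
\[
\sum_{|\va|\le Q}\prod_j\vol S_j(\va)\lesssim\int_{X^*}\vol\big\{\vb:|\vb|\le Q+1,\ \vx_j\in S_j^*(\vb)\text{ for all }j\big\}\,d\vx.
\]
At every point of $X^*$, the matrix with rows $\vf_j(\vx_j)$ has an $m\times m$ minor of size $\gtrsim1$. So the integrand is $\lesssim Q^{N-m}\prod_j(Q\sigma_j)$, as required.
\end{proof}

\subsection{The convergence statements}

Put $c=d-s$. We record two consequences of \eqref{keyineq}. Since $r_j\le1$, we have $(\min_jr_j)^{-c}\le\prod_jr_j^{-c}$, and so
\begin{equation}\label{conseq1}
|\va|^{N+\eta}(\eps_1\cdots\eps_m)^{1-c}(\delta_1\cdots\delta_m)^{1-c}\ge1.
\end{equation}
Since $r_j=\eps_j/\delta_j\gtrsim\eps_j$, we also have
\begin{equation}\label{conseq2}
|\va|^{N+\eta}\,\Omega(\eps_1,\dots,\eps_m)\,(\delta_1\cdots\delta_m)^{1-2c}\gtrsim1.
\end{equation}
Below, $Q$ runs over powers of two, and a solution $\va$ is assigned to the $Q$ with $Q/2<|\va|\le Q$. If $\delta_1\cdots\delta_m\gtrsim Q^{-1/10}$, then \eqref{delta} gives $\max(\gamma_{j,0},\gamma_{j,1})\gtrsim Q^{-1/5}$ for every $j$. For large $Q$ we thus have the implication
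\begin{equation}\label{implic}
\delta_1\cdots\delta_m\gtrsim Q^{-1/10}\quad\Longrightarrow\quad\max_{|\alpha|\le1}|\partial^\alpha F_j(\vx_j)|\ge Q^{3/4}\ \text{ for all }j.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}, convergence case]
Put $\Delta_Q=\psi(Q/2)/Q^m$. Since $\psi$ is monotonic, the hypothesis is equivalent to
\begin{equation}\label{dyadic}
\sum_QQ^N\Delta_Q^{1-c}<\infty .
\end{equation}
Let $\vx\in W^\times(\psi)\cap X$ lie outside the null set of Proposition \ref{key} for $\eta=(1-c)/10$, and let $\va$ be a large solution. Then $\eps_1\cdots\eps_m\lesssim\Delta_Q$ and $Q^N\Delta_Q^{1-c}\lesssim1$. So \eqref{conseq1} gives $\delta_1\cdots\delta_m\gtrsim Q^{-1/10}$, and \eqref{implic} applies.

Fix a power of two $C_5\ge1$ that bounds all the numbers $|F_j(\vx_j)|/Q$. These numbers are non-zero. Round each of them up to a power of two. Then, if necessary, double them one at a time, without exceeding $C_5$, until their product is at least $\Delta_Q$. This produces powers of two $\sigma_j$ such that $\vx\in E(Q,\vs)$ and
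\begin{equation}\label{tuples}
\sigma_j\le C_5,\qquad\Delta_Q\le\sigma_1\cdots\sigma_m\le2^m\Delta_Q .
\end{equation}

Every tuple satisfying \eqref{tuples} has $\sigma_*\le2\Delta_Q^{1/m}\lesssim Q^{-N/m}$, so Lemma \ref{transversal} applies to it. If $\sigma_i$ is its least entry, then $\Omega(\vs)\asymp\Delta_Q^{1-c}\prod_{j\ne i}\sigma_j^c$. Once the other entries are chosen, there are $O(1)$ choices of $\sigma_i$. Summing geometric series, we find
\[
\sum_{\vs}Q^N\Omega(\vs)\lesssim Q^N\Delta_Q^{1-c},
\]
where the sum is over the tuples of powers of two satisfying \eqref{tuples}. By \eqref{dyadic} and Lemma \ref{HC}, the points that lie in $\bigcup_{\vs} E(Q,\vs)$ for infinitely many $Q$ form an $\HH^s$-null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Now $c<\frac12$. Put $\vs_Q=(\psi_j(Q/2)/Q)_{1\le j\le m}$. The series in the theorem is $\sum_hh^n\,\Omega(\psi_1(h)/h,\dots,\psi_m(h)/h)$. By monotonicity, its convergence is equivalent to $\sum_QQ^N\Omega(\vs_Q)<\infty$.

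Let $\vx\in W(\psi_1,\dots,\psi_m)\cap X$ lie outside the null set of Proposition \ref{key} for $\eta=(1-2c)/10$. A large solution $\va$ satisfies $\Omega(\eps_1,\dots,\eps_m)\lesssim\Omega(\vs_Q)\lesssim Q^{-N}$. So \eqref{conseq2} gives $\delta_1\cdots\delta_m\gtrsim Q^{-1/10}$. By \eqref{implic}, $\vx\in E(Q,\vs_Q)$ for infinitely many $Q$. The entries of $\vs_Q$ are $O(1/Q)$, so Lemmas \ref{transversal} and \ref{HC} finish the proof.
\end{proof}

\subsection{The divergence case and the corollaries}

For divergence it is enough to make one factor small. We use \cite[Corollary 1]{BBV}, stated here for analytic manifolds.

\begin{thmBBV}
Let $\mathcal M\subset\R^n$ be a connected analytic manifold of dimension $e$ that lies in no affine hyperplane. Let $g$ be a $C^2$ function on $\mathcal M$, let $\psi_0$ be an approximating function, and let $e-1<s'<e$. Suppose that $\sum_hh^n(\psi_0(h)/h)^{s'+1-e}=\infty$. Then the set of $\vy\in\mathcal M$ such that
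\[
|p+\mathbf q\cdot\vy+g(\vy)|<\psi_0(|\mathbf q|)
\]
for infinitely many $(p,\mathbf q)\in\Z\times(\Z^n\setminus\{0\})$ has infinite $\HH^{s'}$-measure.
\end{thmBBV}

\begin{proof}[Proof of Theorem \ref{thm1}, divergence case]
Write $\vf_1=f_0\cdot(1,\tilde\vf)$ on an open set where the first coordinate $f_0$ does not vanish. The map $\tilde\vf$ is not constant, so on a smaller open set it has constant rank $e\ge1$. There we can choose analytic coordinates $(\vy,\vy')\in\R^e\times\R^{d_1-e}$ such that $\tilde\vf$ depends only on $\vy$ and is an embedding in that variable. Its image $\mathcal M$ lies in no affine hyperplane. We restrict all the variables to small relatively compact balls.

Let $\psi_0(h)=C^{-1}h^{1-m}\psi(Ch)$, where $C$ is a large power of two, and let $s'=s-d+e$. By dyadic condensation, the series in Theorem BBV diverges. Fix $\vy',\vx_2,\dots,\vx_m$ and apply that theorem with $g=g_1/f_0$. Each resulting $\va=(p,\mathbf q)$ satisfies $|\va|\lesssim|\mathbf q|$ and
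\[
\prod_j|F_j(\vx_j)|\lesssim\psi_0(|\mathbf q|)\,|\mathbf q|^{m-1}=C^{-1}\psi(C|\mathbf q|),
\]
with constants independent of $C$. For large $C$ the product is therefore less than $\psi(|\va|)$.

So every slice of $W^\times(\psi)$ obtained by fixing $(\vy',\vx_2,\dots,\vx_m)$ has infinite $\HH^{s'}$-measure. By \cite[Theorem 7.7]{Mattila}, the upper integral of these measures over the $d-e$ fixed variables is $\lesssim\HH^s(W^\times(\psi))$. Hence $\HH^s(W^\times(\psi))=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Take $\vf_j(x)=(1,x,\dots,x^n)$ and $\psi(h)=h^{-w}$. Take $g_j=0$, or $g_j(x)=x^{n+1}$ in the monic case. The series in Theorem \ref{thm1} converges exactly when $s>s_0:=m-1+(n+1)/(w+m)$. This gives the dimension, and shows that $\HH^{s_0}(L_{n,m}(w))=\infty$. It also shows that $\HH^{s_0}(L_{n,m}(w+1/i))=0$ for every $i\ge1$, which proves the statement on exact exponents.
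\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Here $d=m$, and the series in Theorem \ref{thm2} is $\sum_hh^{n-(v+1)s}$. This gives the upper bound. The lower bound belongs to the divergence theory of \cite{BBB}, but we include a short proof.

Fix $0<\kappa<\frac14$. By Minkowski's theorem, every $\vx\in X$ has infinitely many $\va$ with $\eps_j\lesssim|\va|^{-N/m}$ for all $j$. Apply \eqref{conseq2} with $c$ and $\eta$ small. For Lebesgue almost every $\vx$, it shows that $\delta_j\gtrsim|\va|^{-\kappa}$ for all such large $\va$. By \eqref{delta}, $|F_j'(x_j)|\gtrsim|\va|^{1-\kappa}$. Since $|F_j''|\lesssim|\va|$, each $F_j$ has a zero within $|\va|^{-N/m+2\kappa}$ of $x_j$.

For each $\va\ne0$ there are finitely many $\vz\in X^*$ with $F_j(z_j)=0$ for all $j$. We have shown that the balls of radius $|\va|^{-N/m+2\kappa}$ about these points cover almost every point of $X$ infinitely often. By the Mass Transference Principle \cite{BV}, raising the radii to a power $\mu>1$ leaves a limsup set of dimension at least $m/\mu$. Choose $\mu$ so that the new radii are $|\va|^{-v-1-\kappa}$. The resulting set lies in $W(\psi,\dots,\psi)$ and has dimension at least $(N-2m\kappa)/(v+1+\kappa)$. Now let $\kappa\to0$.
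\end{proof}

\section{The role of the hypotheses}

We end with three examples. The first two concern the assumptions of Theorem \ref{thm1}, and the third explains the range in Theorem \ref{thm2}.

\begin{example}
Nondegeneracy cannot be weakened to linear independence over $\mathbb Q$. Let $n=m=2$, $g_1=g_2=0$ and $\vf_1(x)=(1,x,\lambda)$, where $\lambda$ is a Liouville number. The vectors $\va=(p,0,q)$ show that $W^\times(h\mapsto h^{-w})=U$ for every $w>0$.
\end{example}

\begin{example}
The variables must be independent. On the diagonal $x_1=\dots=x_m$, the inequality \eqref{poly} becomes $|P(x_1)|<H(P)^{-w/m}$. By \cite{BS,Bernik83}, for $w>mn$ its solution set there has dimension $m(n+1)/(w+m)$. This is $m$ times the value that the formula of Theorem \ref{thm1} would give for a curve. In the proof, independence enters through Lemma \ref{step}(i): each form has digits of its own, so the costs of the different forms add up.
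\end{example}

\begin{example}
The exponent $2-2c$ in Proposition \ref{key} cannot in general be increased. Take $n=m=2$, points $x_1\ne x_2$, and $P(x)=(qx-p)^2$ with $\rho=|x_1-p/q|$ small. Then $|\va|\asymp q^2$, $r_1\asymp\delta_1\asymp\rho$ and $r_2\asymp\delta_2\asymp1$. So \eqref{keyineq} reads
\[
q^{6+2\eta}\rho^{3(1-c)}\gtrsim1 .
\]
Letting $\eta\to0$, this says that $x_1$ has irrationality exponent at most $2/(1-c)$ for $\HH^{2-c}$-almost every $(x_1,x_2)$. By the Jarn\'\i k--Besicovitch theorem, this bound is best possible.

The proof of Theorem \ref{thm2} needs the exponent of $\delta_j$ in \eqref{keyineq} to exceed $1$, that is, $c<\frac12$. A longer range for that theorem would therefore require a different argument. No such restriction arises for Theorem \ref{thm1}, because the exponent $1-c$ in \eqref{conseq1} is always positive.
\end{example}

\end{document}
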